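\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\def\A{{\cal A}}
\def\C{{\cal C}}
\def\D{{\cal D}}
\def\E{{\cal E}}
\def\G{{\cal G}}
\def\H{{\cal H}}
\def\O{{\cal O}}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\MM{{\mathbb M}}
\def\Q{\Omega}
\def\a{\alpha}
\def\e{\varepsilon}
\def\f{\varphi}
\def\th{\theta}
\def\Tr{\operatorname{Tr}}
\def\la{\langle}
\def\ra{\rangle}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}

\title{Conformal Nets,\\ Conditional Entropy\\
and Hyperfiniteness without the Split Property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the local von Neumann algebras of every local, diffeomorphism
covariant net on two-dimensional Minkowski space are injective. On a separable
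Hilbert space they are thus trivial or isomorphic to the hyperfinite factor of
type III$_1$. No discreteness of the spectrum, trace class condition or split
property is assumed, and all three can fail in this setting. In their place we
use an inequality for conditional entropies which involves only the central
charges. Together with locality, it forces certain random walks on the core of
a local algebra to have zero entropy, and this yields a hypertrace.
\end{abstract}

\section{Introduction}

The local algebras of Quantum Field Theory are expected to be universal: in
every model they should be copies of the hyperfinite III$_1$ factor. The purpose
of this paper is to derive this from the bare axioms of two-dimensional
Conformal Field Theory.

The known route to hyperfiniteness goes through the split property. A nuclearity
or trace class condition provides type I factors between nested local algebras,
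and these exhaust the algebra of an open region \cite{BuWi,BDF}. D'Antoni, Longo
and Radulescu \cite{DLR} showed what can happen otherwise. Their M\"obius
covariant nets on the full Fock space are twisted local and have a finite
partition function below a maximal temperature, yet the cores of the local
algebras are isomorphic to $L(\mathbb F_\infty)\otimes B(\ell^2)$. See \cite{LTU}
for related constructions by free products. One would like to know whether
algebras of this kind can occur in a local theory.

On $S^1$, diffeomorphism covariance excludes them. Morinelli, Tanimoto and Weiner
proved that it implies the split property \cite{MTW}, and Henriques and Tener
that it implies the trace class condition \cite{HT}. In two dimensions this route
is closed, for \cite{MTW} also contains a local, diffeomorphism covariant net
which is not split. The conformal Hamiltonian of a two-dimensional net need not
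have discrete spectrum, and the partition function may diverge at every
temperature. To our knowledge, no general result on hyperfiniteness was available
for such nets.

We show (Theorem \ref{main}) that {\it the local algebras of every
two-dimensional conformal net are injective}.

The proof constructs no type I factors. We test a local algebra with a unital
completely positive map $\th$ from the $d\times d$ matrices into it, and consider
the conditional entropy $H(\th|Y)$ of this $d$-level system given a commuting
algebra $Y$. There are three steps. First, if $\th$ is localized in the negative
half-line at time zero and $0<a<b$, then
$$
H(\th|\A(b,\infty))-H(\th|\A(a,\infty))\le\frac{c_++c_-}{6}\,\log\frac ba\ ,
$$
where $c_\pm$ are the central charges. The bound is independent of $\th$ and of
$d$, and it is our only use of diffeomorphism covariance. Second, by locality, a
region with many disjoint translates carries essentially no more information
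about $\th$ than a measurement can extract. We place such maps at all dyadic
scales and use the chain rule to compare this fact with the first step. The
outcome is that, for suitably localized $\th$, even the whole commutant exceeds
the measurable information only by $o(\log d)$. Third, we let $\th$ record a
random walk on the unitary group of the core. The second step then says that this
walk has zero entropy. As in the case of groups \cite{Av,KV}, zero entropy
produces an invariant mean, here a hypertrace.

For local nets which are only M\"obius covariant we obtain a sufficient condition
for injectivity, but we do not settle the general case. It is stated as a problem
at the end.

\section{General properties of conformal nets in two dimensions}

We adopt the setting of \cite[Section 2]{KL}. Minkowski space, with coordinates
$(t,x)$, is conformally embedded in the Einstein cylinder $\E$, and $G$ denotes
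the universal cover of $PSL(2,\RR)\times PSL(2,\RR)$. A local M\"obius covariant
net on Minkowski space extends uniquely to $\E$ \cite{BGL,KL}, so we work there.
A {\it conformal net} assigns to each double cone $\O\subset\E$ a von Neumann
algebra $\A(\O)$ on a Hilbert space $\H$, subject to the following conditions.
\begin{description}
\item[\textnormal{\textsc{1. Isotony}:}] {\it $\A(\O_1)\subset\A(\O_2)$ if
$\O_1\subset\O_2$.}
\item[\textnormal{\textsc{2. Locality}:}] {\it The algebras of spacelike
separated double cones commute.}
\item[\textnormal{\textsc{3. M\"obius covariance}:}] {\it There is a continuous
unitary representation $U$ of $G$ with $U(g)\A(\O)U(g)^*=\A(g\O)$. The generator
$P$ of the time translations of Minkowski space is positive.}
\item[\textnormal{\textsc{4. Vacuum}:}] {\it There is a unit $G$-invariant vector
$\Q$, unique up to a phase, and it is cyclic for $\bigvee_\O\A(\O)$.}
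\item[\textnormal{\textsc{5. Diffeomorphism covariance}:}] {\it $U$ extends to a
continuous projective unitary representation of the group of conformal
diffeomorphisms of $\E$ preserving space and time orientation. The net is
covariant under it, and $U(\gamma)$ commutes with $\A(\O)$ if $\gamma$ acts
identically on $\O$.}
\end{description}
We write $\a_g=\operatorname{Ad}U(g)$ and $\omega=\la\Q,\cdot\,\Q\ra$. An operator
$y$ is {\it smooth} if $g\mapsto\a_g(y)$ is norm $C^\infty$ on $G$. By smearing
over $G$, the smooth elements of $\A(\O)$ are strongly dense in it.

The time-zero circle of $\E$ is $\RR\cup\{\infty\}$. If $I$ is an interval of it,
$\A(I)$ will be the algebra of the double cone with base $I$. Disjoint intervals
give commuting algebras. We put
$$
M_a=\A(-\infty,a),\qquad W_a=\A(a,\infty),\qquad M=M_0\ .
$$
A diffeomorphism $\gamma$ of the time-zero circle acts conformally by
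$x\pm t\mapsto\gamma(x\pm t)$. We use this for affine maps, for M\"obius maps near
the identity, and for diffeomorphisms of $\RR$ with compact support.

The next proposition collects the known facts that we need.

\begin{Prop}\label{gen} Let $\A$ be a conformal net.
\begin{itemize}
\item[$(i)$] The vacuum is cyclic and separating for each $\A(\O)$, and
$M_a'=W_a$. The modular group $\Delta_a^{it}$ of $(M_a,\Q)$ is the group of boosts
of rapidity $2\pi t$ of the wedge over $(-\infty,a)$. In particular
$K_a=-\log\Delta_a$ satisfies, on smooth vectors for $G$,
\begin{equation}\label{KP}
K_b-K_a=2\pi(b-a)P\ .
\end{equation}
\item[$(ii)$] Each $\A(\O)$ is unitarily equivalent to $M$. It is a factor of
type III$_1$ unless $\H=\CC\Q$.
\item[$(iii)$] Let $c=c_++c_-$ be the sum of the central charges, and let $\gamma$
be a compactly supported diffeomorphism of $\RR$. Then $U(\gamma)\Q$ is a smooth
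vector for $G$ and
\begin{equation}\label{schw}
\la U(\gamma)\Q,PU(\gamma)\Q\ra=\frac{c}{12\pi}\int_\RR\phi'(x)^2\,dx\ ,
\qquad\phi=(\gamma')^{-1/2}\ .
\end{equation}
\end{itemize}
\end{Prop}

For $(i)$ see \cite{BGL,KL}. Part $(ii)$ holds because $G$ is transitive on double
cones and a boost invariant vector is $G$-invariant, so that the modular group is
ergodic; cf. \cite{GL}. In $(iii)$ the vector lies in the vacuum space of the
subnet $\mathrm{Vir}_{c_+}\otimes\mathrm{Vir}_{c_-}$ \cite{KL}, and the statement
is the transformation law of the stress-energy tensor \cite{GW},
\cite[Sections 2 and 3]{FH}.

\subsection{Conditional entropy given a von Neumann algebra}

We denote by $S(\cdot\|\cdot)$ Araki's relative entropy of normal positive
functionals, and by $S(\cdot)$ the von Neumann entropy. Our reference is
\cite{OP}. If $\Psi$ is a vector and $X$ a von Neumann algebra, $\Psi_X$ is the
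vector functional on $X$. In terms of Connes' spatial derivative,
\begin{equation}\label{spatial}
S(\Psi_X\|\f)=-\la\Psi,\log(d\f/d\Psi_{X'})\Psi\ra\ .
\end{equation}

Let $R=\MM_d$ be a matrix algebra, $Y$ a von Neumann algebra, and $\rho$ a normal
state of $R\otimes Y$ with restriction $\rho_Y$ to $Y$. The {\it conditional
entropy} is
$$
H(R|Y)_\rho=-S(\rho\,\|\Tr\otimes\rho_Y)\ .
$$
The following properties are known, and we indicate the proofs. For duality in
this generality see also \cite{LL,BGR}.

\begin{Lemma}\label{ent}
\begin{itemize}
\item[$(i)$] $|H(R|Y)|\le\log d$. The function $\rho\mapsto H(R|Y)_\rho$ is
concave, and equals $S(r)$ on a product state $r\otimes\f$. It does not decrease
when $\rho$ is pulled back along a normal unital completely positive map
$Y_1\to Y$.
\item[$(ii)$] $S(\rho\|\Tr\otimes\f)=-H(R|Y)_\rho+S(\rho_Y\|\f)$ for every normal
positive functional $\f$ on $Y$. Hence the \emph{chain rule} holds:
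$$
H(R_1\otimes R_2|Y)=H(R_1|Y)+H(R_2|R_1\otimes Y)\ .
$$
\item[$(iii)$] \emph{Continuity}: if $\|\rho-\rho'\|\le2\eta$, then
$$
|H(R|Y)_\rho-H(R|Y)_{\rho'}|\le2\eta\log d+\beta(\eta)\ ,
$$
where $\beta\le2$ is a universal function with $\beta(\eta)\to0$ as $\eta\to0$.
This applies to the states of two unit vectors at distance at most $\eta$.
\item[$(iv)$] \emph{Duality}: if $Y$ acts on ${\cal K}$ and
$\Psi\in\CC^d\otimes{\cal K}$ is a unit vector, then
$H(R|Y)_\Psi=-H(R|Y')_\Psi$.
\end{itemize}
\end{Lemma}

\begin{proof}
$(i)$ follows from the positivity, joint convexity and monotonicity of the
relative entropy, and from $\rho\le d\,\Tr\otimes\rho_Y$.

$(ii)$ is the conditional expectation formula \cite[Theorem 5.15]{OP} for
$d^{-1}\Tr\otimes\mathrm{id}$. For the chain rule, apply it to the algebra
$R_1\otimes Y$ with $\f=\Tr\otimes\rho_Y$.

$(iii)$ is the Alicki--Fannes--Winter bound \cite{Wi}. Its proof uses only $(i)$
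and the inequality
$$
H(R|Y)_\rho\le\sum\lambda_iH(R|Y)_{\rho_i}-\sum\lambda_i\log\lambda_i\ ,
\qquad\rho=\sum\lambda_i\rho_i\ .
$$
The latter follows from $(ii)$, from Donald's identity
$S(\rho\|\sigma)=\sum\lambda_iS(\rho_i\|\sigma)-\sum\lambda_iS(\rho_i\|\rho)$ with
$\sigma=\Tr\otimes\rho_Y$, and from $S(\rho_i\|\rho)\le-\log\lambda_i$.

$(iv)$: After cutting down by their supports, $\Psi_Y$ and $\Psi_{Y'}$ are
faithful. Let $D=d\Psi_Y/d\Psi_{Y'}$. By (\ref{spatial}) with $X=R\otimes Y$ we
have $H(R|Y)=\la\Psi,(1\otimes\log D)\Psi\ra$. Exchanging $Y$ and $Y'$ replaces
$D$ by $D^{-1}$.
\end{proof}

Let $N$ be a von Neumann algebra on $\H$. A {\it probe of size $d$} in $N$ is a
unital completely positive map $\th:\MM_d\to N$. For a von Neumann algebra
$Y\subset N'$, we denote by $H(\th|Y)$ the conditional entropy of the state
$e\otimes y\mapsto\omega(\th(e)y)$. We also set
$$
E(\th)=\inf\sum_z\lambda_zS(\psi_z\circ\th)\ ,
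$$
the infimum being over all finite convex decompositions
$\omega|_N=\sum_z\lambda_z\psi_z$ into states. This is the entropy left after the
best measurement on $N'$. The difference $S(\omega\circ\th)-E(\th)$ is the entropy
of $\th$ in the sense of Connes, Narnhofer and Thirring \cite{CNT}.

The next lemma is a finite de Finetti theorem. The method of successive
measurements is taken from \cite{BH,BPH}.

\begin{Lemma}\label{dF}
Let $\th$ be a probe of size $d\ge2$ in $N$, and let $B_1,\dots,B_m\subset N'$ be
mutually commuting von Neumann algebras, with $m=d^6$. Then
$H(\th|B_j)\ge E(\th)-3$ for some $j$.
\end{Lemma}

\begin{proof}
We construct inductively finite partitions of unity $\{f_z\}$ by positive elements
of $B_1\vee\dots\vee B_{j-1}$, starting from $\{1\}$ for $j=1$. At stage $j$ put
$\lambda_z=\omega(f_z)$, and ignore outcomes of probability zero. Let
$\omega_z=\lambda_z^{-1}\omega(f_z\,\cdot)$, a state of $N\vee B_j$, and let
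$r_z=\omega_z\circ\th$. Define a functional on $\MM_d\otimes B_j$ by
$$
C_z(e\otimes y)=\omega_z(\th(e)y)-r_z(e)\omega_z(y)\ .
$$
Expanding in matrix units, we find a matrix unit $e$ and a selfadjoint contraction
$y_z\in B_j$ with $|C_z(e\otimes y_z)|\ge\|C_z\|/2d^2$. The next partition is
$f_{z\pm}=f_z(1\pm y_z)/2$.

The conditional probabilities are $q_\pm=(1\pm\omega_z(y_z))/2$, and
$$
r_{z\pm}=r_z\pm\frac{C_z(\cdot\otimes y_z)}{2q_\pm}\ .
$$
(If one of the $q_\pm$ vanishes, then $C_z(\cdot\otimes y_z)=0$ and so $C_z=0$.)
Therefore, in the Hilbert--Schmidt norm of density matrices,
$$
\sum_\pm q_\pm\|r_{z\pm}\|_2^2-\|r_z\|_2^2\ \ge\ \|C_z(\cdot\otimes y_z)\|_2^2
\ \ge\ \frac{\|C_z\|^2}{4d^4}\ .
$$
Since $\sum\lambda_z\|r_z\|_2^2$ stays in $[0,1]$, there is a stage $j\le m$ at
which $\sum\lambda_z\|C_z\|^2\le4d^4/m=4/d^2$. The state defining $H(\th|B_j)$ is
then within $2/d$ of $\sum\lambda_z\,r_z\otimes\omega_z|_{B_j}$. By concavity the
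conditional entropy of this mixture is at least $\sum\lambda_zS(r_z)\ge E(\th)$.
Continuity costs at most $2d^{-1}\log d+2\le3$.
\end{proof}

\section{Central charge and conditional entropy}

We begin with a balance between entropy and modular energy. It is a variant of the
sum rule of Ceyhan and Faulkner \cite{CF}.

\begin{Lemma}\label{balance}
Let $\C$ be a Hilbert space with a faithful density matrix $\kappa$. Let
$\Psi\in\CC^d\otimes\H\otimes\C$ be a unit vector with $\Psi_{W_a}=\omega|_{W_a}$,
in which $|K_a|$ and $-\log\kappa$ have finite expectation. Then
$$
H(R|W_a)_\Psi=\la\Psi,(K_a-\log\kappa)\Psi\ra
-S(\Psi_{M_a\otimes B(\C)}\|\,\omega\otimes\kappa)\ .
$$
\end{Lemma}

\begin{proof}
Put $Y=M_a\otimes B(\C)$, so that $Y'=W_a$. Since $\Psi_{W_a}=\omega|_{W_a}$, the
spatial derivative of $\Tr\otimes\,\omega\otimes\kappa$ with respect to
$\Psi_{W_a}$ is $1\otimes\Delta_a\otimes\kappa$. By (\ref{spatial}),
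$$
S(\Psi_{R\otimes Y}\|\Tr\otimes\,\omega\otimes\kappa)
=\la\Psi,(K_a-\log\kappa)\Psi\ra\ .
$$
By Lemma \ref{ent} $(ii)$ and $(iv)$, the left side is
$H(R|W_a)+S(\Psi_Y\|\omega\otimes\kappa)$.
\end{proof}

The right side of the next inequality is the value of the conditional mutual
information of three adjacent intervals that is familiar from the physics
literature \cite{CH}. The choice of diffeomorphism in the proof is modelled on the
derivation of quantum energy inequalities in \cite{FH}.

\begin{Prop}\label{log}
Let $\th$ be a probe in $\A(I)$, where $I$ has compact closure in $(-\infty,0)$.
Then, for $0<a<b$,
$$
H(\th|W_b)-H(\th|W_a)\le\frac c6\,\log\frac ba\ .
$$
\end{Prop}

\begin{proof}
It suffices to prove the bound $\frac c6(b-1)$ for $a=1$. Indeed dilation
covariance then gives $\frac c6(b/a-1)$ in general, and we may subdivide $(a,b)$
geometrically.

Smear $\th$ over a small neighbourhood of the identity of $G$ and mix it with a
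small multiple of the normalized trace. This changes the state on
$\MM_d\otimes W_1$ arbitrarily little in norm. By continuity we may thus assume
that the matrix $(\th(e_{ij}))$ is invertible and has smooth entries in
$\A(-r,0)$, for some $r>0$. Its square root $(y_{li})$ then has smooth entries in
$\A(-r,0)$, and $\th(e_{ij})=\sum_ly_{li}^*y_{lj}$.

Given $\Lambda>1$ and $\e>0$, choose a smooth function $\phi>0$ with $\phi=1$ on
$[1,\infty)$ and near $-\infty$, with $\phi=\Lambda^{-1/2}$ on $[-r,0]$, and with
$$
\int\phi'^2\le1+\e\ ,\qquad\int(\phi^{-2}-1)=0\ .
$$
To do so, take $\phi$ almost linear on $[0,1]$. To the left of $-r$, let it pass
very slowly from $\Lambda^{-1/2}$ to $2$ and then to $1$. Constant stretches at the
levels $\Lambda^{-1/2}$ and $2$ do not affect the first integral, and can be
inserted so as to make the second vanish.

Let $\gamma$ be the compactly supported diffeomorphism with $\gamma'=\phi^{-2}$.
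It is the identity on $[1,\infty)$, so $U(\gamma)$ commutes with $W_1$. On
$[-r,0]$ it agrees with an affine map $g$ of slope $\Lambda$, so
$\a_\gamma(y_{li})=\a_g(y_{li})$. With $\Phi=U(\gamma)\Q$, set
$$
\Psi=\sum_{i,l}|i\ra\otimes U(\gamma)y_{li}\Q\otimes|l\ra
=\sum_{i,l}|i\ra\otimes\a_g(y_{li})\Phi\otimes|l\ra\ .
$$
The first expression shows that $\Psi$ induces the state
$e\otimes y\mapsto\omega(\th(e)y)$ on $\MM_d\otimes W_1$. In particular it restricts
to $\omega$ on $W_1$ and on $W_b$. The second shows that $\Psi$ is a smooth vector.
Moreover $\sum y_{li}^*y_{li}=1$ and
$\|[P,\a_g(y)]\|=\Lambda^{-1}\|[P,y]\|$, so (\ref{schw}) gives
$$
\la\Psi,P\Psi\ra\le\la\Phi,P\Phi\ra+\frac{C_\th}{\Lambda}
\le\frac{c(1+\e)}{12\pi}+\frac{C_\th}{\Lambda}\ ,
$$
where $C_\th$ does not depend on $\Lambda$ or $\e$.

Apply Lemma \ref{balance} to $W_1$ and to $W_b$, with $\C=\CC^d$ and $\kappa=1/d$.
The relative entropy on $M_b\otimes B(\C)$ is at least that on $M_1\otimes B(\C)$.
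Hence, by (\ref{KP}),
$$
H(\th|W_b)-H(\th|W_1)\le\la\Psi,(K_b-K_1)\Psi\ra=2\pi(b-1)\la\Psi,P\Psi\ra\ .
$$
Now let $\Lambda\to\infty$ and $\e\to0$.
\end{proof}

\subsection{Probes at all scales}

Fix a norm on the Lie algebra of $G$, and write $|h|\le\e$ if $h=\exp X$ with
$\|X\|\le\e$. We scale the norm so that, for $0\le\e\le1/2$, the following three
maps of the time-zero circle satisfy $|h|\le\e$: the translation by $\e$, the
rotation by $\e$ in the angle $2\arctan x$, and
$$
g_\e(x)=\frac{x-\e}{1-\e x}\ .
$$
Note that $g_\e$ maps $(-\infty,0)$ onto $(-1/\e,-\e)$.

Let $L\ge1$. We call a probe $\th$ of size $d$ in $M$ {\it $(L,\eta)$-regular} if
there are a Hilbert space $\C$ and a unit vector
$\Psi\in\CC^d\otimes\H\otimes\C$ such that
\begin{gather*}
\la\Psi,(e\otimes y)\Psi\ra=\omega(\th(e)y),\qquad e\in\MM_d,\ y\in W_0,\\
\|U(h)\Psi-\Psi\|\le\eta,\qquad|h|\le e^{-L}.
\end{gather*}
For such a probe we put $\hat\th=\a_{g_\e}\circ\th$ with $\e=e^{-L}$. This is a
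probe in $\A(-e^L,-e^{-L})$. We also put
$$
D(\th)=E(\th)-H(\th|W_0)-10\,\eta\log d-7\ .
$$
For $0<\delta<1$, let $B(\delta)$ be the algebra generated by $\A(-\delta,\delta)$
and by the algebra of the interval $\{|x|>1/\delta\}\cup\{\infty\}$.

\begin{Lemma}\label{site}
Let $\th$ be $(L,\eta)$-regular of size $d\ge2$, and let
$0<a\le\delta\le e^{-L}/4d^6$. Then
$$
H(\hat\th|B(\delta))-H(\hat\th|W_a)\ge D(\th)\ .
$$
\end{Lemma}

\begin{proof}
Let $\e=e^{-L}$ and $N=\A(-1/\e,-\e)$. The vector $\hat\Psi=U(g_\e)\Psi$ induces
the state $e\otimes y\mapsto\omega(\hat\th(e)y)$ on $\MM_d\otimes N'$, and
$\|\hat\Psi-\Psi\|\le\eta$. Since $\a_{g_\e}:M\to N$ is an isomorphism preserving
$\omega$, we have $E(\hat\th)=E(\th)$.

Let $h_j$ be the rotation by $4j\delta\le\e$, for $0\le j<d^6$. The algebra
$B(\delta)$ is attached to two arcs of length less than $4\delta$, centred at $0$
and $\infty$. Their images under the $h_j$ are mutually disjoint. They lie within
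angular distance $\e$ of $0$ or $\infty$, so they do not meet $(-1/\e,-\e)$. By
locality, Lemma \ref{dF} applies to the algebras $B_j=\a_{h_j}(B(\delta))$, and
$H(\hat\th|B_j)\ge E(\th)-3$ for some $j$.

Now $H(\hat\th|B_j)$ is the conditional entropy given $B(\delta)$ in the vector
$U(h_j)^*\hat\Psi$, whose distance from $\hat\Psi$ is at most $3\eta$. Hence
$$
H(\hat\th|B(\delta))\ge E(\th)-6\eta\log d-5\ .
$$
Similarly $H(\hat\th|W_a)$ is the conditional entropy given $W_0$ in the translate
of $\hat\Psi$ by $-a$, whose distance from $\Psi$ is at most $2\eta$. Hence
$H(\hat\th|W_a)\le H(\th|W_0)+4\eta\log d+2$.
\end{proof}

\begin{Thm}\label{sum}
Suppose that for all large $\nu\in\mathbb N$ we are given an
$(L_\nu,\eta_\nu)$-regular probe $\th_\nu$ in $M$ of size $d_\nu\ge2$, with
$$
\log d_\nu\le\frac{2^\nu}{24}\ ,\qquad\sum_\nu2^{-\nu}L_\nu<\infty\ .
$$
Then there is $\nu_0$ such that
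$$
\sum_{\nu_0<\nu\le\mu}2^{-\nu}D(\th_\nu)\le\frac c3\qquad\text{for all }\mu>\nu_0\ .
$$
\end{Thm}

\begin{proof}
Choose $\nu_0\ge5$ so large that $\sum_{\nu>\nu_0}2^{-\nu}L_\nu\le1/16$. Define
$$
\Lambda_{\nu_0}=2^{\nu_0},\qquad\Lambda_\nu=2\Lambda_{\nu-1}+2L_\nu,\qquad
\delta_\nu=e^{-\Lambda_\nu/2}\ .
$$
Then $2^\nu\le\Lambda_\nu\le2^{\nu+1}$. Moreover
$\log4+6\log d_\nu+L_\nu\le2^{\nu-1}$ for $\nu>\nu_0$, that is,
$\delta_\nu\le e^{-L_\nu}/4d_\nu^6$.

Call an interval of length $\Lambda_\nu$ a {\it block} of level $\nu$. If
$\nu>\nu_0$, it is the union of a central interval of length $2L_\nu$, which we
call a {\it site} of level $\nu$, and two blocks of level $\nu-1$. Subdividing the
block $(0,\Lambda_\mu)$ down to level $\nu_0$, we get disjoint sites, of which
$2^{\mu-\nu}$ have level $\nu$. Number them in order of decreasing level.

If the $j$-th site has level $\nu$ and centre $s$, let $\vartheta_j$ be the probe
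$\hat\th_\nu$ dilated by $e^s$. It is localized in
$(-e^{s+L_\nu},-e^{s-L_\nu})$; denote its domain by $R_j$. These intervals are
disjoint. Hence the product of the $\vartheta_j$ is a probe $\Theta$ on
$\bigotimes_jR_j$, localized in $(-b,-1)$ with $b=e^{\Lambda_\mu}$. By Proposition
\ref{log} and the chain rule,
\begin{equation}\label{chain}
\sum_j\Big[H(R_j|R_{<j}\otimes W_b)-H(R_j|R_{<j}\otimes W_1)\Big]
\le\frac c6\,\Lambda_\mu\le\frac c3\,2^\mu\ ,
\end{equation}
where $R_{<j}=\bigotimes_{i<j}R_i$.

Consider the $j$-th site, of level $\nu$ and centre $s$, and dilate by $e^{-s}$.
Every earlier site has level at least $\nu$, so it lies outside the block of level
$\nu$ centred at $s$. After the dilation its probe therefore takes values in
$B(\delta_\nu)$. The dilated $W_b$ is also contained in $B(\delta_\nu)$, because
$e^{-s}b\ge1/\delta_\nu$. Multiplying the earlier probes with the inclusion of
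$W_b$, and dilating, we obtain a normal unital completely positive map
$R_{<j}\otimes W_b\to B(\delta_\nu)$. By monotonicity,
$$
H(R_j|R_{<j}\otimes W_b)\ge H(\hat\th_\nu|B(\delta_\nu))\ .
$$
Again by monotonicity,
$$
H(R_j|R_{<j}\otimes W_1)\le H(\vartheta_j|W_1)=H(\hat\th_\nu|W_a)\ ,
\qquad a=e^{-s}\le\delta_\nu\ .
$$
By Lemma \ref{site} the $j$-th term of (\ref{chain}) is thus at least
$D(\th_\nu)$. Summing over the sites gives the assertion.
\end{proof}

\section{Hyperfiniteness. Random walks on the core}

We now construct probes to which Theorem \ref{sum} applies. We use the standard
theory of crossed products and injectivity \cite{Ta}.

Write $\Delta=\Delta_0$, $K=K_0$, and let $\sigma$ be the modular group of
$(M,\Q)$. On $L^2(\RR)$ let $s$ be the position operator, and define $p$ by
$(e^{itp}\zeta)(s)=\zeta(s-t)$. The core $\tilde M\subset M\otimes B(L^2(\RR))$ is
generated by the unitaries $e^{itp}$ and by the operators
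$$
(\pi(y)\zeta)(s)=\sigma_{-s}(y)\zeta(s),\qquad y\in M\ .
$$
It commutes with $\Delta^{it}\otimes e^{-itp}=e^{-it(K+p)}$. Up to normalization,
its canonical trace takes the value $\omega(y)\int g(p)e^{-p}dp$ on $\pi(y)g(p)$,
for bounded $g$ of compact support.

Let $q$ be the spectral projection of $p$ for the interval $(0,1)$, and put
$$
N=q\tilde Mq+\CC(1-q)\ .
$$
Choose a unit vector $f\in L^2(\RR)$ whose wave function in the variable $p$ is
smooth, has compact support, and is a nonzero multiple of $e^{-p/2}$ on $[0,1]$.
Put $\xi=\Q\otimes f$. Evaluating on the elements $q\pi(y)e^{itp}q$, we see that
the vector state of $\xi$ agrees on $q\tilde Mq$ with a multiple of the canonical
trace. So it defines a faithful normal tracial state $\tau$ on $N$, whose
$L^2$-norm we denote by $\|\cdot\|_2$. Let $T:\tilde M\to M$ be the slice map by
the vector state of $f$. It is unital and completely positive, and
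$\omega\circ T=\tau$ on $N$.

Let $\G$ be the set of functions $g\in C_c^\infty(0,1)$ of the form
$g(p)=\int\check g(t)e^{itp}dt$ with $\int|\check g(t)|\exp(|t|^{4/5})dt<\infty$.
It is invariant under conjugation and under multiplication by $e^{itp}$. It
contains the Gevrey functions of order $9/8$ supported in $(0,1)$, hence a bounded
sequence converging pointwise to the indicator function of $(0,1)$. Therefore
$$
\D=\operatorname{span}\{g_1(p)\pi(y)g_2(p):\ g_1,g_2\in\G,\ y\in M\text{ smooth}\}
$$
is a selfadjoint, weakly dense subspace of $q\tilde Mq$. The unitaries $e^{ia}$,
$a=a^*\in\D$, generate $N$.

Fix a list $u_1,\dots,u_n$ of such unitaries, $n\ge2$, which contains $1$ and is
invariant, with multiplicities, under taking adjoints. For a word
$w=(i_1,\dots,i_k)$ put $u_w=u_{i_k}\cdots u_{i_1}$, and let $\mathbb E_k$ be the
average over the $n^k$ words of length $k$. Below, $C$ denotes constants depending
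on this list but not on $k$. Define a probe of size $n^k$ in $M$ and a unit vector
by
$$
\th^{(k)}(e_{ww'})=n^{-k}T(u_w^*u_{w'})\ ,\qquad
\Psi_k=n^{-k/2}\sum_w|w\ra\otimes u_w\xi\ .
$$
Since $W_0$ commutes with $\tilde M$, we have
$\la\Psi_k,(e\otimes y)\Psi_k\ra=\omega(\th^{(k)}(e)y)$ for $y\in W_0$.

The variable $s$ measures how far along the boosts the walk has acted. We first
show that it moves diffusively. This is the Markov type inequality for cocycles,
cf. \cite{NP}.

\begin{Lemma}\label{diff}
$\mathbb E_k\|su_w\xi\|^2\le C(k+1)$.
\end{Lemma}

\begin{proof}
The operator $s$ commutes with $\pi(M)$, and $[s,g(p)]=-ig'(p)$. Hence each
$a\in\D$ preserves the domain of $s$, and $[s,a]\in q\tilde Mq$. It follows that
$b(u)=u^*su-s$ is a selfadjoint element of $N$ for every product $u$ of the $u_i$.
It satisfies
$$
b(uv)=v^*b(u)v+b(v)\ ,\qquad\|su\xi\|\le\|s\xi\|+\|b(u)\|_2\ .
$$
Let $Q$ be the selfadjoint contraction $z\mapsto n^{-1}\sum u_i^*zu_i$ of
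$L^2(N,\tau)$, and put $\beta_k=\mathbb E_kb(u_w)$. The cocycle identity gives
$\beta_k=(1+Q+\dots+Q^{k-1})\beta_1$, so that $\la\beta_1,\beta_k\ra\ge0$. It also
gives $vb(v)v^*=-b(v^*)$, so that
$$
\|b(uv)\|_2^2=\|b(u)\|_2^2+\|b(v)\|_2^2-2\la b(u),b(v^*)\ra\ .
$$
Average over a letter $u$ and an independent word $v$ of length $k$. Since $v^*$
has the same distribution as $v$, the last term becomes
$-2\la\beta_1,\beta_k\ra\le0$. By induction
$\mathbb E_k\|b(u_w)\|_2^2\le k\,\mathbb E_1\|b(u_w)\|_2^2$.
\end{proof}

\begin{Prop}\label{walk} For $k\ge2$:
\begin{itemize}
\item[$(i)$] $H(\th^{(k)}|W_0)\le C\log k$;
\item[$(ii)$] $\th^{(k)}$ is $(6\pi k^{9/10},Ck^{-1/15})$-regular.
\end{itemize}
\end{Prop}

\begin{proof}
$(i)$: Let $\Sigma\supset[0,1]$ be the compact spectral support of $f$ for $p$.
Each $u_i$ commutes with $K+p$. It also preserves the spectral subspace of $p$ for
$\Sigma$, because $u_i-1\in q\tilde Mq$. Thus the spectral supports of $\Psi_k$ for
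$K+p$ and for $p$ lie in $\Sigma$, and its spectral support for $K$ is bounded
independently of $k$.

Apply Lemma \ref{balance} with $\C=L^2(\RR)$ and
$\kappa=Z^{-1}\exp(-(s^2+p^2)/k)$, where $Z=(2\sinh(1/k))^{-1}\le k$. Dropping the
relative entropy and using Lemma \ref{diff}, we get
$$
H(\th^{(k)}|W_0)\le\la\Psi_k,K\Psi_k\ra+k^{-1}\la\Psi_k,(s^2+p^2)\Psi_k\ra+\log k
\le C+\log k\ .
$$

$(ii)$: We keep the notation $\a_h$ for $\operatorname{Ad}(U(h)\otimes1)$. Put
$m=\exp(|s|^{4/5})$. For a bounded operator $z$ on $\H\otimes L^2(\RR)$ define
$$
\nn z=\|z\|+\|mzm^{-1}\|
+\sup_{\ell\ge0}\ \sup_{|h|\le e^{-2\pi\ell}}
\exp(\ell^{4/5})\,\|(\a_h(z)-z)m^{-1}\|\ .
$$
This norm is submultiplicative, since
$$
(\a_h(zz')-zz')m^{-1}=\a_h(z)\,(\a_h(z')-z')m^{-1}
+(\a_h(z)-z)m^{-1}\,(mz'm^{-1})\ .
$$
The operators on which it is finite form a unital Banach algebra. We claim that
this algebra contains $\D$.

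It contains $g(p)$ for $g\in\G$, because $g(p)$ is fixed by $\a_h$ and
$\|me^{itp}m^{-1}\|\le\exp(|t|^{4/5})$. Next let $y\in M$ be smooth. The operator
$\pi(y)$ commutes with $m$. The boost of rapidity $2\pi s$ acts on the Lie algebra
of $G$ with norm at most $Ce^{2\pi|s|}$. So, for $|h|\le e^{-2\pi\ell}$,
$$
\|\a_h(\sigma_{-s}(y))-\sigma_{-s}(y)\|
\le C_y\min\{1,e^{2\pi(|s|-\ell)}\}
\le e\,C_y\exp(|s|^{4/5}-\ell^{4/5})\ .
$$
The second inequality holds because
$\ell^{4/5}-|s|^{4/5}\le1+(\ell-|s|)$ when $|s|\le\ell$. Thus
$\nn{\pi(y)}<\infty$, which proves the claim. Consequently $\nn{u_v}\le C^j$ for
every word $v$ of length $j\ge1$.

Now put $\Lambda=k^{9/10}$, let $\chi$ be the projection $\{|s|\le\Lambda\}$, and
let $|h|\le e^{-6\pi\Lambda}$. Taking $\ell=3\Lambda$, we find, for every word $v$
of length at most $\lceil k^{2/3}\rceil$,
$$
\|(\a_h(u_v)-u_v)\chi\|\le C^{k^{2/3}}
\exp\big(\Lambda^{4/5}-(3\Lambda)^{4/5}\big)
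\le C^{k^{2/3}}\exp(-k^{18/25})\ .
$$
Since $18/25>2/3$, this is $O(k^{-1})$.

Cut each word $w$ of length $k$, at the same places, into at most $2k^{1/3}$
consecutive pieces $v_1,v_2,\dots$ of length at most $\lceil k^{2/3}\rceil$. Let
$w_i$ be the initial part of $w$ that precedes $v_i$. Since $U(h)\xi=\xi$,
telescoping gives
\begin{align*}
\|U(h)u_w\xi-u_w\xi\|&\le\sum_i\|(\a_h(u_{v_i})-u_{v_i})u_{w_i}\xi\|\\
&\le\sum_i\big(Ck^{-1}+2\Lambda^{-1}\|su_{w_i}\xi\|\big)\ .
\end{align*}
Take the quadratic mean over $w$ and use Lemma \ref{diff}. This yields
$$
\|U(h)\Psi_k-\Psi_k\|\le Ck^{1/3}\big(k^{-1}+k^{1/2-9/10}\big)\le Ck^{-1/15}\ .
\qedhere
$$
\end{proof}

\begin{Cor}\label{zero}
$\liminf_{k\to\infty}E(\th^{(k)})/k=0$.
\end{Cor}

\begin{proof}
Apply Theorem \ref{sum} to $\th_\nu=\th^{(k_\nu)}$, where
$k_\nu=\lfloor2^\nu/(24\log n)\rfloor$. Its hypotheses hold by Proposition
\ref{walk} $(ii)$. By the same proposition,
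$$
D(\th_\nu)\ge E(\th_\nu)-Ck_\nu^{14/15}\ .
$$
The series $\sum2^{-\nu}k_\nu^{14/15}$ converges and $E\ge0$. Therefore
$\sum2^{-\nu}E(\th_\nu)<\infty$, and so $E(\th_\nu)/k_\nu\to0$.
\end{proof}

\subsection{The hypertrace}

\begin{Thm}\label{main}
Let $\A$ be a conformal net on two-dimensional Minkowski space. Then $\A(\O)$ is
injective for every double cone $\O$ of $\E$, in particular for every double cone
and every wedge of Minkowski space. If $\H$ is separable and $\H\ne\CC\Q$, each of
these algebras is isomorphic to the hyperfinite factor of type III$_1$.
\end{Thm}

\begin{proof}
Keep the list $u_1,\dots,u_n$ fixed and let $\e>0$. By Corollary \ref{zero} there
are $k$ and a finite convex decomposition $\omega|_M=\sum\lambda_z\psi_z$ with
$$
\sum_z\lambda_zS(\psi_z\circ\th^{(k)})\le\e k\ .
$$
Each $\psi_z$ is the state of a unit vector $\zeta_z\in\H$. Let $\rho_{z,0}$ be the
projection onto $\zeta_z\otimes f$, and define density matrices of finite rank by
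$$
\rho_{z,j+1}=n^{-1}\sum_iu_i\rho_{z,j}u_i^*\ .
$$
The state $\psi_z\circ\th^{(k)}$ is given by the Gram matrix of the vectors
$n^{-k/2}u_w(\zeta_z\otimes f)$, which has the same nonzero eigenvalues as
$\rho_{z,k}$. Since $S(\rho_{z,0})=0$, there is $j<k$ with
$$
\sum_z\lambda_z\big(S(\rho_{z,j+1})-S(\rho_{z,j})\big)\le\e\ .
$$
By Pinsker's inequality,
\begin{align*}
S(\rho_{z,j+1})-S(\rho_{z,j})
&=\frac1n\sum_iS(u_i\rho_{z,j}u_i^*\,\|\,\rho_{z,j+1})\\
&\ge\frac1{2n}\sum_i\|u_i\rho_{z,j}u_i^*-\rho_{z,j+1}\|_1^2\ .
\end{align*}
One of the $u_i$ is $1$. So the density matrix $\rho=\sum_z\lambda_z\rho_{z,j}$
satisfies
$$
\|u_i\rho u_i^*-\rho\|_1\le2\sqrt{2n\e}\ ,\qquad i=1,\dots,n\ .
$$
Moreover $\rho$ induces the state $\tau$ on $N$. Indeed
$\sum\lambda_z\rho_{z,0}$ induces $\sum\lambda_z\psi_z\circ T=\omega\circ T=\tau$,
and $\tau$ is invariant under each $\operatorname{Ad}u_i$.

Let $\e\to0$, then let the list increase, and take weak$^*$ limit points. We obtain
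a state $\f$ of $B(\H\otimes L^2(\RR))$ which restricts to $\tau$ on $N$ and is
invariant under $\operatorname{Ad}e^{ia}$ for all $a=a^*\in\D$. The elements
$y\in N$ with $\f(yX)=\f(Xy)$ for all bounded $X$ form a $*$-subalgebra. It is
closed in $\|\cdot\|_2$, because $|\f(yX)|$ and $|\f(Xy)|$ are at most
$\|y\|_2\|X\|$. As it contains a generating set, it is all of $N$. Thus $\f$ is a
hypertrace extending the faithful normal trace $\tau$, and $N$ is injective
\cite{Co}.

Hence $q\tilde Mq$ is injective, and so is the reduction of $\tilde M$ by the
central support of $q$. The dual action translates $p$, and the translates of $q$
have supremum $1$. Therefore $\tilde M$ is injective. By Takesaki duality,
$M\otimes B(L^2(\RR))$ is a crossed product of $\tilde M$ by $\RR$, so $M$ is
injective.

The remaining statements follow from Proposition \ref{gen} $(ii)$ and from the
uniqueness of the injective III$_1$ factor with separable predual \cite{Co,Ha}.
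\end{proof}

\begin{Cor} Let $\A$ be a conformal net.
\begin{itemize}
\item[$(i)$] Every M\"obius covariant subnet of $\A$, diffeomorphism covariant or
not, has injective local algebras. In particular none of them has core
$L(\mathbb F_\infty)\otimes B(\ell^2)$.
\item[$(ii)$] If $\O_1$ and $\O_2$ are spacelike separated, the product map
$\A(\O_1)\odot\A(\O_2)\to B(\H)$ extends to the minimal $C^*$-tensor product.
\end{itemize}
\end{Cor}

\begin{proof}
$(i)$: The local algebras of a subnet are invariant under the modular groups. By
Takesaki's theorem they are ranges of conditional expectations, hence injective,
and so are their cores.

$(ii)$: $\A(\O_1)$ is injective, hence semidiscrete, and
$\A(\O_2)\subset\A(\O_1)'$. The claim follows from \cite{EL}.
\end{proof}

Part $(ii)$ is what survives of the split property. The product map need not be
normal, by the example in \cite{MTW}. Still, correlations between spacelike
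separated observables are always weak limits of tensor product correlations.

\smallskip\noindent
\emph{Remark.} Diffeomorphism covariance entered only through Proposition
\ref{log}, and the value of the constant played no role. The same proof therefore
gives injectivity for any local M\"obius covariant net, in two dimensions or on
$S^1$, such that
$$
\sup_\th\big(H(\th|W_2)-H(\th|W_1)\big)<\infty\ ,
$$
the supremum being over probes of all sizes localized in relatively compact
intervals of $(-\infty,0)$. Locality was used for many intervals at once, in Lemma
\ref{site} and in forming the probe $\Theta$. Twisted locality in the sense of
\cite{DLR}, which compares an interval only with its complement, does not suffice
for these steps.

\smallskip\noindent
{\it Problem.} Are the local algebras of every local M\"obius covariant net
injective, even when the above supremum is infinite?

\begin{thebibliography}{99}

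\bibitem{Av} A. Avez: ``Entropie des groupes de type fini'', C. R. Acad. Sci.
Paris S\'er. A {\bf 275}, 1363--1366 (1972).

\bibitem{BGR} B. Bergh, L. Gao, M. Rahaman: ``Conditioning on subalgebras --
entropy duality and generalized quantum Stein's lemma in von Neumann algebras'',
arXiv:2610.00772.

\bibitem{BH} F.G.S.L. Brand\~ao, A.W. Harrow: ``Quantum de Finetti theorems under
local measurements with applications'', Commun. Math. Phys. {\bf 353}, 469--506
(2017).

\bibitem{BPH} F.G.S.L. Brand\~ao, M. Piani, P. Horodecki: ``Generic emergence of
classical features in quantum Darwinism'', Nature Commun. {\bf 6}, 7908 (2015).

\bibitem{BGL} R. Brunetti, D. Guido, R. Longo: ``Modular structure and duality in
conformal quantum field theory'', Commun. Math. Phys. {\bf 156}, 201--219 (1993).

\bibitem{BDF} D. Buchholz, C. D'Antoni, K. Fredenhagen: ``The universal structure
of local algebras'', Commun. Math. Phys. {\bf 111}, 123--135 (1987).

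\bibitem{BuWi} D. Buchholz, E. Wichmann: ``Causal independence and the
energy-level density of states in local quantum field theory'', Commun. Math.
Phys. {\bf 106}, 321--344 (1986).

\bibitem{CH} H. Casini, M. Huerta: ``A finite entanglement entropy and the
c-theorem'', Phys. Lett. B {\bf 600}, 142--150 (2004).

\bibitem{CF} F. Ceyhan, T. Faulkner: ``Recovering the QNEC from the ANEC'',
Commun. Math. Phys. {\bf 377}, 999--1045 (2020).

\bibitem{Co} A. Connes: ``Classification of injective factors'', Ann. of Math.
{\bf 104}, 73--115 (1976).

\bibitem{CNT} A. Connes, H. Narnhofer, W. Thirring: ``Dynamical entropy of
$C^*$ algebras and von Neumann algebras'', Commun. Math. Phys. {\bf 112},
691--719 (1987).

\bibitem{DLR} C. D'Antoni, R. Longo, F. Radulescu: ``Conformal nets, maximal
temperature and models from free probability'', J. Operator Theory {\bf 45},
195--208 (2001).

\bibitem{EL} E.G. Effros, E.C. Lance: ``Tensor products of operator algebras'',
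Adv. Math. {\bf 25}, 1--34 (1977).

\bibitem{FH} C.J. Fewster, S. Hollands: ``Quantum energy inequalities in
two-dimensional conformal field theory'', Rev. Math. Phys. {\bf 17}, 577--612
(2005).

\bibitem{GW} R. Goodman, N.R. Wallach: ``Projective unitary positive-energy
representations of Diff$(S^1)$'', J. Funct. Anal. {\bf 63}, 299--321 (1985).

\bibitem{GL} D. Guido, R. Longo: ``The conformal spin and statistics theorem'',
Commun. Math. Phys. {\bf 181}, 11--35 (1996).

\bibitem{Ha} U. Haagerup: ``Connes' bicentralizer problem and uniqueness of the
injective factor of type III$_1$'', Acta Math. {\bf 158}, 95--148 (1987).

\bibitem{HT} A.G. Henriques, J.E. Tener: ``A genus zero functorial CFT associated
to the vacuum sector of a conformal net'', arXiv:2608.24437.

\bibitem{KV} V.A. Kaimanovich, A.M. Vershik: ``Random walks on discrete groups:
boundary and entropy'', Ann. Probab. {\bf 11}, 457--490 (1983).

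\bibitem{KL} Y. Kawahigashi, R. Longo: ``Classification of two-dimensional local
conformal nets with $c<1$ and 2-cohomology vanishing for tensor categories'',
Commun. Math. Phys. {\bf 244}, 63--97 (2004).

\bibitem{LL} R. Liu, L. van Luijk: ``An entropic characterization of Haag
duality'', arXiv:2609.13550.

\bibitem{LTU} R. Longo, Y. Tanimoto, Y. Ueda: ``Free products in AQFT'', Ann.
Inst. Fourier {\bf 69}, 1229--1258 (2019).

\bibitem{MTW} V. Morinelli, Y. Tanimoto, M. Weiner: ``Conformal covariance and the
split property'', Commun. Math. Phys. {\bf 357}, 379--406 (2018).

\bibitem{NP} A. Naor, Y. Peres: ``Embeddings of discrete groups and the speed of
random walks'', Int. Math. Res. Not. 2008, rnn076.

\bibitem{OP} M. Ohya, D. Petz: ``Quantum Entropy and Its Use'', Springer-Verlag,
Berlin 1993.

\bibitem{Ta} M. Takesaki: ``Theory of Operator Algebras II, III'',
Springer-Verlag, Berlin 2003.

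\bibitem{Wi} A. Winter: ``Tight uniform continuity bounds for quantum entropies:
conditional entropy, relative entropy distance and energy constraints'', Commun.
Math. Phys. {\bf 347}, 291--313 (2016).

\end{thebibliography}
\end{document}
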